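# Generic curves from finite Galois conditions: fundamental groups, Ceresa cycles, and Chow groups over $\overline{\mathbf Q}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zarhin showed that a large Galois group on the 2-torsion forces a hyperelliptic Jacobian to have no extra endomorphisms. We show that conditions of this kind force much more. If a curve of genus $g\ge3$ has mod 2 Galois image $\mathrm{Sp}_{2g}(\mathbf F_2)$, then the Galois image on its pro-2 fundamental group contains the whole mapping class group, and its Ceresa cycle has infinite order modulo algebraic equivalence. There is a parallel theorem on fundamental groups for polynomials with Galois group $S_n$. We also prove that the Jacobian $J$ of $y^2=x^7+2x^2+682$ has $CH^2(J_{\overline{\mathbf Q}})/\ell$ infinite for every prime $\ell$.

## 1. Introduction

Throughout, $K\subset\overline K\subset\mathbf C$ is a number field with absolute Galois group $G_K$, and $\operatorname{End}$ denotes geometric endomorphisms.

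Zarhin proved that the Jacobian $J$ of $y^2=f(x)$, with $\deg f=n\ge5$, has $\operatorname{End}J=\mathbf Z$ when $\operatorname{Gal}(f)$ is $S_n$ or $A_n$ [Z1], a Mathieu group, or one of many projective linear groups [Z2]. Thus a finite condition on $J[2]$ certifies that a given curve resembles the very general one. This paper extends that principle from endomorphisms to fundamental groups and to algebraic cycles of higher codimension.

### 1.1. The fundamental group

Let $U/K$ be one of the following:

1. a smooth projective curve of genus $g\ge3$, with Jacobian $J$;
2. the complement in $\mathbf P^1$ of the roots of a separable $f\in K[x]$ of degree $n\ge5$.

Let $\Pi$ be the pro-2 completion of $\pi_1(U(\mathbf C))$, and let $\rho:G_K\to\operatorname{Out}(\Pi)$ be the outer Galois representation. Let $\Gamma$ be the mapping class group of $U(\mathbf C)$, which may permute the punctures. Let $\Delta$ be the closure of its image in $\operatorname{Out}(\Pi)$.

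**Theorem A.** *In case 1, assume that $\operatorname{Gal}(K(J[2])/K)=\mathrm{Sp}_{2g}(\mathbf F_2)$. In case 2, assume that $\operatorname{Gal}(f)=S_n$ and that $\operatorname{disc}f$ has odd valuation at some prime not dividing 2. Then $\rho(G_K)\supset\Delta$.*

For a plane quartic, the hypothesis says that the 28 bitangents have the largest possible Galois group.

**Corollary.** *Under these hypotheses, let $Y\to U_{\overline K}$ be any connected étale Galois cover of 2-power degree, with smooth compactification $\overline Y$. Then the Jacobian of $\overline Y$ has the same endomorphism ring and Mumford–Tate group as that of a very general cover of the same topological type.*

For even $n$, the curve $y^2=f(x)$ is one member of this infinite tower.

Matsumoto and Tamagawa [MT] used Hilbert irreducibility to show that curves with $\rho(G_K)\supset\Delta$ exist. Hoshi [Ho] calls them *monodromically full* and studies them in genus zero. Hain and Matsumoto [HM] proved a Zariski-density analogue, assuming both large monodromy and a non-torsion Ceresa class. Conditions on $J[2]$ were previously known to control the Tate module [Z3, LSTX, Ye]. Theorem A shows that they control the entire nonabelian representation.

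### 1.2. The Ceresa cycle

Let $C/K$ have genus $g\ge3$ and Jacobian $J$. Put
$$T=T_2J,\qquad V=J[2],\qquad \Lambda=(\textstyle\bigwedge^3T)(-1)/T,$$
where $T$ is embedded by wedging with the polarization. The Ceresa cycle $[C]-[-1]_*[C]$ on $J$ has an Abel–Jacobi class $\nu(C)\in H^1(K,\Lambda)$. This class does not depend on the choice or existence of a base point [HM].

Write $\omega=\langle\ ,\ \rangle$ for the Weil pairing on $V$. Consider the symmetric trilinear forms $t$ on $V$ satisfying
$$t(x,x,y)=c\,\langle x,y\rangle\quad\text{for some constant }c=c(t)\in\mathbf F_2 .$$
Let $E$ be the space of these forms, modulo the forms $\omega\wedge\lambda$ with $\lambda\in V^*$. The forms with $c=0$ are the alternating ones, and forms with $c=1$ exist (§4). So there is an exact sequence of $\mathrm{Sp}(V)$-modules
$$0\to\Lambda/2\to E\xrightarrow{\ c\ }\mathbf F_2\to0.\tag{1}$$

**Theorem B.**

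1. *The reduction of $\nu(C)$ modulo 2 is the class of the extension (1). In particular, it depends only on $J[2]$ with its Weil pairing.*
2. *If $E^{G_K}=0$, then $\nu(C)$ has infinite order, and so does the Ceresa cycle for every base point. This holds if $G_K$ is transitive on the totally isotropic 3-dimensional subspaces of $J[2]$. It also holds if $g\ge4$ and the mod 2 image is $\mathrm O^\pm_{2g}(\mathbf F_2)$.*
3. *If the mod 2 image is $\mathrm{Sp}_{2g}(\mathbf F_2)$, the Ceresa cycle has infinite order modulo algebraic equivalence.*

Ceresa [Ce] treated the very general complex curve. Over number fields there are results for special curves, a certification algorithm [ELS], a Northcott theorem on an open subset of moduli [GZ], and methods using semistable reduction [SR]. The note [MW] uses theta characteristics to show that the base-point component of the cycle is non-torsion, and asks for a more direct link. That component is the one discarded in $\Lambda$. I know of no earlier criterion for $\nu(C)$ in terms of $J[2]$ alone.

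The prime 2 is essential. For odd $\ell$, a hyperelliptic curve can have full mod $\ell$ image, although its Ceresa cycle is algebraically trivial.

### 1.3. Chow groups modulo primes

Totaro [To] proved that a very general complex principally polarized abelian threefold has $CH^2/\ell$ infinite for every prime $\ell$. His argument needs transcendental parameters. Over $\overline{\mathbf Q}$, Schoen [Sch] proved infiniteness for the cube of the Fermat cubic when $\ell\equiv1\pmod 3$, and Scavia [Sca] extended this to all $\ell>5$. To my knowledge, no example over $\overline{\mathbf Q}$ was known for $\ell=2$, $3$ or $5$.

**Theorem C.** *Let $C/K$ have genus 3, with $\operatorname{End}J=\mathbf Z$. Suppose that, at some place of residue characteristic $p$, the stable reduction of $C$ is irreducible with one node and its normalization is not supersingular. Then $CH^2(J_{\overline K})/\ell$ is infinite for every prime $\ell\ne p$. Moreover, the Griffiths group $\operatorname{Griff}^2(J_{\overline K})$ has infinite rank.*

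**Example.** *The Jacobian $J$ of*
$$y^2=x^7+2x^2+682$$
*has $CH^2(J_{\overline{\mathbf Q}})/\ell$ infinite for every prime $\ell$.*

Indeed, $682=2\cdot11\cdot31$, so the polynomial is Eisenstein at 2. Over $\mathbf Q_{11}$ it is an Eisenstein quadratic times a quintic with separable reduction. Its Galois group therefore contains a 7-cycle and a transposition, and equals $S_7$. By Zarhin's theorem, $\operatorname{End}J=\mathbf Z$. At $p=11$ and $p=31$ the reduction has one node, with normalization $y^2=x^5+2$. This curve is ordinary because $p\equiv1\pmod5$. Now apply Theorem C at both primes.

The proof of Theorem C, in §5, can be read independently of §§2–4.

## 2. A Frattini property of mapping class groups

Let $G=\mathrm{Sp}_{2g}(\mathbf F_2)$ in case 1 and $G=S_n$ in case 2. Let $\Gamma_0$ be the kernel of the natural surjection $\Gamma\to G$. We use [FM] for standard facts about mapping class groups.

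**Proposition 2.1.** *If $M$ is a simple $\mathbf F_2[G]$-module, every cocycle $\phi:\Gamma\to M$ vanishes on $\Gamma_0$.*

*Proof.* The restriction of $\phi$ to $\Gamma_0$ is a $\Gamma$-equivariant homomorphism. The cocycle identity gives
$$\phi(\gamma^2)=(1+\gamma)\phi(\gamma),\qquad (1+\gamma)\phi(\delta)=(1+\delta)\phi(\gamma)\ \text{ if }\gamma\delta=\delta\gamma.\tag{2}$$

*Case 1.* By Humphries [Hu], $\Gamma_0$ is generated by the squares $T_a^2$ of Dehn twists about nonseparating curves. Suppose that $m=\phi(T_a^2)\ne0$. We also write $a$ for the class of the curve in $V=H_1(U(\mathbf C),\mathbf F_2)$.

The stabilizer of the curve in $\Gamma$ maps onto the stabilizer $P$ of $a$ in $G$. Hence $m$ is fixed by $P$, which is a maximal parabolic subgroup.

We use the Curtis–Richen classification [Cu]. For $\mathrm{Sp}_{2g}(\mathbf F_2)$, it says that a Sylow 2-subgroup fixes a unique line in each simple module, and that the stabilizer of this line determines the module. Here that stabilizer is $G$ or $P$, so $M$ is $\mathbf F_2$ or $V$. The first possibility contradicts (2).

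So $M=V$. Put $x_a=\phi(T_a)$, so that $m=\langle x_a,a\rangle a$. Choose nonseparating curves $b,c$ such that $a,b,c$ bound a pair of pants. Their classes are nonzero and sum to zero, so they are distinct. By (2),
$$\langle x_b,a\rangle a=\langle x_a,b\rangle b,$$
and therefore $\langle x_a,b\rangle=0$. Likewise $\langle x_a,c\rangle=0$. Thus $\langle x_a,a\rangle=0$, a contradiction.

*Case 2.* Let $\sigma_1,\dots,\sigma_{n-1}$ be the standard half twists. The group $\Gamma_0$ is normally generated by $\sigma_1^2$. Suppose that $m_{12}=\phi(\sigma_1^2)\ne0$.

This vector is fixed by $S_2\times S_{n-2}$. Its translates $m_{ij}$, indexed by unordered pairs, span $M$. The sphere relation $\sigma_1\cdots\sigma_{n-1}^2\cdots\sigma_1=1$ gives
$$\sum_{j\ne i}m_{ij}=0\quad\text{for every }i.\tag{3}$$
For $k\ge3$ put $u_k=m_{1k}+m_{2k}$. These vectors span $(1+\sigma_1)M$, and they sum to zero by (3). By (2),
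$$m_{12}=\sum_{k\in I}u_k$$
for some nonempty proper subset $I\subset\{3,\dots,n\}$.

Applying a transposition $(k\,l)$ with $k\in I$ and $l\in\{3,\dots,n\}\setminus I$ gives $u_k=u_l$. By symmetry all the $u_k$ are equal, and so they equal $m_{12}$. Since they sum to zero, $n$ is even.

We now have $m_{ij}+m_{jk}+m_{ik}=0$ for all distinct $i,j,k$. Together with (3), this makes $M$ a quotient of the module of even subsets of $\{1,\dots,n\}$ modulo complementation, via $\{i,j\}\mapsto m_{ij}$. That module is simple, so it equals $M$. It carries the pairing $\langle A,B\rangle=|A\cap B|\bmod 2$, and $\sigma_k$ acts as the transvection along $m_{k,k+1}$.

For $k\ge3$, the vectors $m_{12}$ and $m_{k,k+1}$ are independent, since $n\ge6$. As in case 1, (2) shows that $\phi(\sigma_1)$ is orthogonal to $m_{k,k+1}$. Hence it is orthogonal to
$$m_{34}+m_{56}+\dots+m_{n-1,n}=m_{12}.$$
Thus $(1+\sigma_1)\phi(\sigma_1)=0$, a contradiction. ∎

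The kernel of $\operatorname{Out}(\Pi)\to\mathrm{GL}(H_1(U(\mathbf C),\mathbf F_2))$ is pro-2, by the Burnside–Hall theorem. So $\Gamma\to G$ extends to a surjection $\Delta\to G$ with pro-2 kernel.

**Proposition 2.2.** *No proper closed subgroup of $\Delta$ surjects onto $G$.*

*Proof.* Suppose that one does. Then there are a finite quotient $D$ of $\Delta$, a surjection $D\to G$ whose kernel $Q$ is a 2-group, and a maximal subgroup $H\subset D$ with $HQ=D$.

The action of $D$ on $D/H$ is primitive, and the image $\overline Q$ of $Q$ is transitive. Let $M$ be the 2-torsion subgroup of the centre of $\overline Q$. It is nontrivial and normal in a primitive group, hence transitive. Being abelian, it is regular and self-centralizing. So $\overline Q=M$.

Thus $D$ acts on $D/H\cong M$ by affine maps. The linear part factors through $G$ and is irreducible by primitivity. The translation part is a cocycle $D\to M$ that is nonzero on $Q$. Since $\Gamma_0$ surjects onto $Q$, this contradicts Proposition 2.1. ∎

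## 3. Proof of Theorem A and its corollary

Let $\mathcal M$ be the stack $\mathcal M_g$ or $[\mathcal M_{0,n}/S_n]$ over $\mathbf Q$. The representation $\rho$ factors through the universal monodromy representation $\pi_1(\mathcal M)\to\operatorname{Out}(\Pi)$. Call the image of the latter $\Delta^{\rm ar}$. The geometric fundamental group has image $\Delta$, which is normal in $\Delta^{\rm ar}$ (see [MT, HM]).

Both $\Delta$ and $\Delta^{\rm ar}$ have image $G$ on mod 2 homology. Hence $\Delta^{\rm ar}/\Delta$ is pro-2.

Put $H=\rho(G_K)$. By hypothesis $H$ surjects onto $G$. Since $H/(H\cap\Delta)$ is pro-2, the image of $H\cap\Delta$ is a normal subgroup of $G$ of 2-power index. By Proposition 2.2, it suffices to show that this image is $G$.

In case 1 this follows from the simplicity of $G$.

In case 2, the only other possibility is $A_n$. The character of $K(\sqrt{\operatorname{disc}f})$ would then factor through the restriction to $G_K$ of the canonical homomorphism
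$$G_{\mathbf Q}\to\Delta^{\rm ar}/\Delta.$$
This homomorphism is unramified at every odd prime $p$. Indeed, it can be computed from any rational point of $\mathcal M$. Take the point given by a monic integral polynomial that is separable modulo $p$. Its outer pro-2 representation is unramified at $p$ by Grothendieck's specialization theorem. This contradicts the hypothesis on $\operatorname{disc}f$. ∎

*Proof of the Corollary.* Let $\widetilde\Gamma$ be the mapping class group of $U(\mathbf C)$ with an added base point. By Theorem A, the image of the arithmetic group $\pi_1(U)$ in $\operatorname{Aut}(\Pi)$ contains the image of $\widetilde\Gamma$.

The cover $Y$ corresponds to an open subgroup $\Pi'\subset\Pi$, and $H_1(\overline Y,\mathbf Z_2)$ is a quotient of $(\Pi')^{\rm ab}$. Let $h$ be a Hodge tensor in $\operatorname{End}(H_1(\overline Y,\mathbf Q))^{\otimes r}$. Hodge classes on abelian varieties are absolutely Hodge [De2]. So there is a number field $L$ over which $Y$ is defined and such that $G_L$ fixes $h$.

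The open subgroup $\pi_1(Y_L)\subset\pi_1(U)$ acts on $H_1(\overline Y,\mathbf Z_2)$ through $G_L$, and so fixes $h$. Consequently a finite-index subgroup of $\widetilde\Gamma$ fixes $h$.

The universal family of pointed covers of this type lives on a finite étale cover of the pointed moduli stack. Its monodromy is the above action of a finite-index subgroup of $\widetilde\Gamma$. By the theorem of the fixed part [De1], $h$ remains Hodge throughout the family. These tensors determine the endomorphism ring and the Mumford–Tate group. ∎

## 4. Proof of Theorem B

### 4.1. Linear algebra

Model $V$ as the even subsets of $\{1,\dots,2g+1\}$, with $\langle A,B\rangle=|A\cap B|\bmod2$. Then
$$t_0(A,B,C)=|A\cap B\cap C|\bmod 2$$
is a symmetric trilinear form with $c(t_0)=1$.

Let $\mathcal X$ be the set of totally isotropic 3-dimensional subspaces of $V$. An element $t\in E$ restricts to an alternating form on each $W\in\mathcal X$. Its value $t(W)\in\mathbf F_2$ on a basis of $W$ is independent of the basis.

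**Lemma 4.1.** *If $t\in E$ vanishes on every $W\in\mathcal X$, then $t=0$.*

*Proof.* Choose a representing form and a symplectic basis $e_i,f_i$. The form vanishes on triples of basis vectors with three distinct indices.

Let $w$ be a basis vector of index $k$, and let $i,j,k$ be distinct. Evaluating on the isotropic triple $(e_i+e_j,\,f_i+f_j,\,w)$ gives $t(e_i,f_i,w)=t(e_j,f_j,w)$. Call this common value $\lambda(w)$, and subtract $\omega\wedge\lambda$ from $t$.

Now $t$ vanishes on every triple of basis vectors whose indices are not all equal. Evaluating on one more isotropic triple gives
$$0=t(e_1+e_2,\ e_1+e_3,\ f_1+f_2+f_3)=t(e_1,e_1,f_1)=c(t).$$
So $t$ vanishes on the remaining triples too. ∎

**Lemma 4.2.** *We have $E^H=0$ if $H\subset\mathrm{Sp}(V)$ is transitive on $\mathcal X$. The same holds if $g\ge4$ and $H=\mathrm O(q)$ for a quadratic refinement $q$ of $\omega$.*

*Proof.* We use the identity
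$$t(x,y,z)+t(x,y,z')+t(x,y,z+z')=0.\tag{4}$$
In the transitive case, an invariant $t$ is constant on $\mathcal X$. Applying (4) to $e_1,e_2,e_3,f_3$ shows that the constant is zero.

In the orthogonal case, Witt's theorem shows that $t(W)$ depends only on whether $q|_W=0$. Choose a totally isotropic 4-space on which $q$ is a nonzero linear form. Applying (4) to a basis with $q(x)=1$ gives $t(W)=0$ when $q|_W\ne0$. Applying it to a basis with $q(x)=q(y)=q(z)=0$ gives the other case.

In both cases, Lemma 4.1 gives $t=0$. ∎

### 4.2. The class modulo 2

The class $\nu(C)$ is the pullback of a universal class $\nu\in H^1(\pi_1(\mathcal M_g),\Lambda)$. On the Torelli group, $\nu$ equals $\pm2\tau$, where $\tau$ is the Johnson homomorphism [Ha, HM].

By Lemma 4.2, $(\Lambda/2)^\Gamma=0$. By inflation–restriction, it therefore suffices to prove part 1 for the restriction of $\nu$ to $\Gamma$.

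Represent $\nu$ by a cocycle. Let $\iota\in\Gamma$ be a hyperelliptic involution; it acts on $\Lambda$ by $-1$. For every $\gamma\in\Gamma$, the commutator $[\gamma,\iota]$ lies in the Torelli group, and
$$\pm2\tau([\gamma,\iota])=\nu([\gamma,\iota])=2\nu(\gamma)+(\gamma-1)\nu(\iota).$$
So $\nu(\iota)$ is invariant modulo 2, and hence divisible by 2. It follows that $\nu$ is cohomologous, up to sign, to the cocycle
$$\kappa(\gamma)=\tau([\gamma,\iota]).$$

We claim that $\kappa(\gamma)\equiv\gamma t_0-t_0$ in $\Lambda/2$. It is enough to check this on Humphries' generators $T_{c_1},\dots,T_{c_{2g}},T_d$. In the hyperelliptic double cover, $c_i$ lies over an arc joining the branch points $i$ and $i+1$. The curve $d$ is one component of the preimage of a circle around the first four branch points. Their classes in $V$ are $c_i=\{i,i+1\}$ and $d=\{1,2,3,4\}$.

Each $T_{c_i}$ commutes with $\iota$ and fixes $t_0$, so both sides vanish on it.

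The curves $d$ and $\iota d$ bound a genus one subsurface containing $c_1$ and $c_2$. Johnson's formula [Jo] gives
$$\kappa(T_d)=\tau(T_dT_{\iota d}^{-1})=\pm\, c_1\wedge c_2\wedge d.$$
By Lemma 4.1, we may compare this with $T_dt_0-t_0$ on each $W\in\mathcal X$. Both vanish if $W\perp d$. Otherwise choose a basis $A,B,C$ of $W$ with $\langle A,d\rangle=1$ and $B,C\perp d$. Then, modulo 2,
$$(T_dt_0-t_0)(W)=|d\cap B\cap C|=\langle B,c_1\rangle\langle C,c_2\rangle+\langle B,c_2\rangle\langle C,c_1\rangle .$$
The second equality holds because $B\cap d$ and $C\cap d$ lie in the span of $c_1,c_2,d$, where it is immediate. The right side is $(c_1\wedge c_2\wedge d)(W)$. This proves part 1.

### 4.3. Infinite order

Suppose that $E^{G_K}=0$. Then (1) does not split, so $\nu(C)\ne0$. Also $(\Lambda/2)^{G_K}=0$, so $H^1(K,\Lambda)$ is torsion-free. Thus $\nu(C)$ has infinite order, and this persists over finite extensions by corestriction. With Lemma 4.2, this proves part 2.

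For part 3, Theorem A shows that the Galois image on $T$ contains $\mathrm{Sp}_{2g}(\mathbf Z_2)$. So $\Lambda\otimes\mathbf Q$ is irreducible under every open subgroup of $G_K$.

Suppose that a nonzero multiple of the Ceresa cycle is algebraically trivial. Over some number field $L$, it is then the image of a degree zero divisor on a curve $D$ under a correspondence. Hence a nonzero multiple of $\nu(C)|_L$ comes from $H^1(L,H_1(D,\mathbf Q_2))$, through a $G_L$-equivariant map
$$H_1(D,\mathbf Q_2)\to\Lambda\otimes\mathbf Q.$$
This map is induced by a morphism of Hodge structures. It is not surjective, since the target has a component of type $(1,-2)$. By irreducibility it is zero, which contradicts part 2. ∎

## 5. Proof of Theorem C

The proof draws on three earlier ideas. Nori [No] took cycles from isogenous Jacobians. Bloch and Esnault [BE] deduced non-divisibility from bounds on torsion. Schoen [Sch] separated cycles using growing residue fields. Here we use a specialization map to an abelian surface over a finite field, and we prescribe its values by moving the node through isogenies.

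### 5.1. Set-up

Fix $\ell\ne p$ and write $A=J$. Let $F$ be the completion of $K$ at the given place, with residue field $k$, and embed $\overline K\subset\overline F$. After enlarging $K$, we may assume that $C$ has stable reduction over $F$ and that both branches of the node are rational.

Let $X$ be the normalization of the reduction. It has genus 2; let $B$ be its Jacobian. The special fibre $S$ of the semiabelian model $\mathcal S$ of $A$ is an extension
$$0\to\mathbf G_m\to S\xrightarrow{\ \pi\ }B\to0 .$$
Let $b\in B(k)$ be its class, and let $e$ be the order of $b$. Then $S$ is the complement of the zero section in a line bundle $\mathcal L$ on $B$ of order $e$.

On any abelian variety, let $\Sigma$ be the map sending a zero-cycle to its sum. Let $\theta$ be twice the class of a symmetric theta divisor on $A$; it is defined over $K$. Put
$$M=\{Z\in CH^2(A_{\overline K}):\Sigma(Z\cdot\theta)=0\}.$$
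The quotient $CH^2(A_{\overline K})/M$ embeds in $A(\overline K)$, so its $\ell$-torsion is finite. It therefore suffices to prove that $M/\ell$ is infinite.

By homotopy invariance and localization, $\pi^*$ identifies
$$CH^2(S_{\bar k})=CH^2(B_{\bar k})\big/\,c_1(\mathcal L)\cdot CH^1(B_{\bar k}).$$
Since $e\,c_1(\mathcal L)=0$, the map $e\Sigma$ is well defined on this group. Composing it with specialization of cycles on $\mathcal S$ [Fu, §20.3] gives a $\operatorname{Gal}(\overline F/F)$-equivariant homomorphism
$$s:M\to B(\bar k).$$

### 5.2. Torsion

**Lemma 5.1.** *The $\ell$-primary torsion subgroup $M\{\ell\}$ is finite.*

*Proof.* We first show that
$$H^3(A_{\overline K},\mathbf Z/\ell)\to H^3(\overline K(A),\mathbf Z/\ell)\tag{5}$$
is nonzero. This is a degeneration argument in the style of Gabber [Ga].

Since $B$ is not supersingular, its geometric Picard number is less than 6. So some class $\eta\in H^2(B_{\bar k},\mathbf Z/\ell)=\bigwedge^2H^1$ is nonzero over $\bar k(B)$. Choose a class
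$$\chi\in H^1(S_{\bar k},\mathbf Z/\ell)=\operatorname{Hom}(S[\ell],\mathbf Z/\ell)$$
that is nontrivial on $\mathbf G_m$. The residue of $\chi\cup\pi^*\eta$ along the zero section of $\mathcal L$ is a nonzero multiple of $\eta$. So $\chi\cup\pi^*\eta$ is nonzero over $\bar k(S)$.

This class is a sum of cup products of characters of $S[\ell]\subset A[\ell]$. Extend the characters to $A[\ell]$ to obtain a class $\alpha\in H^3(A_{\overline K},\mathbf Z/\ell)$.

If $\alpha$ dies under (5), it dies over $F_0(A)$ for some finite extension $F_0$ of $F^{\rm ur}$ over which $A[\ell]$ is rational. Let $\mathcal O$ be the henselized local ring of $\mathcal S_{\mathcal O_{F_0}}$ at the generic point of the special fibre. Over $\mathcal O$, the finite part of the étale map $[\ell]:\mathcal S\to\mathcal S$ is an $S[\ell]$-torsor. Over $\operatorname{Frac}\mathcal O$ it induces the $A[\ell]$-torsor $[\ell]:A\to A$. Hence the restriction of $\alpha$ is the image of $\chi\cup\pi^*\eta$ under the injection
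$$H^3(\bar k(S),\mathbf Z/\ell)=H^3(\mathcal O,\mathbf Z/\ell)\hookrightarrow H^3(\operatorname{Frac}\mathcal O,\mathbf Z/\ell).$$
This is a contradiction, so (5) is nonzero.

Let $N^1$ be the subgroup of $H^3(A_{\overline K},\mathbf Q_\ell/\mathbf Z_\ell(2))\cong(\mathbf Q_\ell/\mathbf Z_\ell)^{20}$ that dies in the function field. We use two consequences of the Merkurjev–Suslin theorem [MS]:

- $N^1$ surjects onto $CH^2(A_{\overline K})\{\ell\}$;
- for the function field, $H^3(\mu_\ell^{\otimes2})\to H^3(\mathbf Q_\ell/\mathbf Z_\ell(2))$ is injective.

By the second, $N^1$ is a proper subgroup. It is Galois-stable and contains $\theta\cup H^1$, which has corank 6.

Since $\dim A=3$ and $\operatorname{End}A=\mathbf Z$, the $\ell$-adic Galois image is open in $\mathrm{GSp}_6$, by Serre [Se1]. So the 14-dimensional representation $H^3/(\theta\cup H^1)$ is irreducible. Therefore $N^1$ has corank 6, and $CH^2(A_{\overline K})\{\ell\}$ is cofinitely generated of corank at most 6.

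Finally, $x\mapsto\theta\cdot(t_x^*\theta-\theta)$ is a homomorphism $A(\overline K)\to CH^2(A_{\overline K})$, where $t_x$ is translation. Its composite with $Z\mapsto\Sigma(Z\cdot\theta)$ is multiplication by a nonzero integer [BL, §5.4]. So $CH^2(A_{\overline K})\{\ell\}$ surjects onto $A(\overline K)\{\ell\}\cong(\mathbf Q_\ell/\mathbf Z_\ell)^6$. The kernel $M\{\ell\}$ is therefore finite. ∎

### 5.3. Moving the node

**Lemma 5.2.** *Let $F'/F$ be finite, with residue field $k'$. Let $P\ne Q$ be points of $X(k')$ such that the order $N$ of $P-Q-b$ is prime to $\ell p$. Then there are a finite extension $F''/F'$ and a class $Z\in M$, fixed by $\operatorname{Gal}(\overline F/F'')$, such that the $\ell$-part of $[F'':F']$ is at most $2^{13}$ and*
$$4s(Z)=\pm\, eN^{10}\,(P+Q-K_X).$$

*Proof.* **Step 1: an isogenous threefold.** We use the uniformization of Raynaud and Faltings–Chai [FC, Chapters II–III]. A principally polarized abelian variety with split semistable reduction of toric rank one corresponds to three data:

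- a principally polarized abelian scheme $\mathcal B$ over the valuation ring;
- a section $\beta$ of $\mathcal B$;
- a point $u$, of positive valuation, in the generic fibre of the Poincaré biextension over $(\beta,\beta)$.

The variety is the analytic quotient $A(\beta,u)=E_\beta/u^{\mathbf Z}$, where $E_\beta$ is the extension of $\mathcal B$ by $\mathbf G_m$ with class $\beta$. Its semiabelian reduction is the special fibre of $E_\beta$. Write $A=A(\beta,u)$, so that $\beta$ reduces to $b$.

The biextension structure gives a homomorphism $E_\beta\to E_{N\beta}$ that is $N$ on $\mathcal B$ and $N^2$ on $\mathbf G_m$. It induces an isogeny
$$\varphi:A(\beta,u)\to A(N\beta,u^{\otimes N^2}).$$
This isogeny pulls the principal polarization back to $N^2$ times the principal polarization. In particular, its kernel is killed by $N^2$.

Lift $P-Q-b$ to an $N$-torsion section of $\mathcal B$, and add it to $\beta$ to obtain $\beta'$. Then $N\beta'=N\beta$. Choose $u'$ over $(\beta',\beta')$ with $u'^{\otimes N^2}=u^{\otimes N^2}$. This is possible over an extension of degree dividing $N^2$: extract roots of prime order one at a time, each step having degree 1 or that prime.

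Put $A'=A(\beta',u')$. It has an analogous isogeny $\varphi'$ with the same target as $\varphi$. Then
$$\psi=N^2\varphi'^{-1}\varphi:A\to A'$$
is an isogeny of degree prime to $p$. It satisfies $\psi^*\theta'=N^4\theta$ and induces $[N^2]$ on $B$. The reduction $\pi':S'\to B$ of $A'$ has extension class $P-Q\ne0$.

**Step 2: the curve and its reduction.** The variety $A'$ is absolutely simple. So, over a further extension of degree at most 2, it is the polarized Jacobian of a smooth curve $C'$ [OU, Se2]. This curve has a stable model $\mathcal C'$, and $\operatorname{Pic}^0(\mathcal C')$ is the semiabelian model of $A'$ [DM].

The dual graph of the geometric special fibre has first Betti number one. By Torelli's theorem, the normalization has exactly one nonrational component, and we may identify it with $X$ compatibly with $B$. Stability leaves two possibilities:

- $X$ with two points $P',Q'$ identified;
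- $X$ attached at one point to a nodal rational curve.

The second gives a split extension, so the first holds, and $P'-Q'=\pm(P-Q)$.

On a genus 2 curve, the only degree 2 pencil is the canonical one. So $\{P',Q'\}$ is $\{P,Q\}$ or its image under the hyperelliptic involution. In either case,
$$P'+Q'-K_X=\pm(P+Q-K_X).\tag{6}$$

**Step 3: the cycle.** Choose $\xi\in\operatorname{Pic}^1(\mathcal C')$ with $4\xi$ equal to the relative canonical class. The scheme of such roots is flat and quasi-finite, with nonempty special fibre. So $\xi$ exists over the integers of a further extension of degree at most $4^6$. Call the resulting field $F''$. It satisfies the stated degree bound.

Let $Z'$ be the image of $j:C'\to A'$, $x\mapsto x-\xi$, and put
$$Z=N^4\psi^*Z'.$$
This cycle is defined over $F''$. It is also defined over $\overline K$: the variety $A'$ is a quotient of $A$ by a finite subgroup, and $C'$ and $\xi$ are determined by $A'$ up to finitely many choices.

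Riemann's theorem gives $j^*\theta'=K_{C'}+2\xi$. So $Z'\cdot\theta'$ has degree 6 and sum $K_{C'}-4\xi=0$. The pullback by an isogeny of a zero-cycle of even degree and sum zero again has sum zero. Since $Z\cdot\theta=\psi^*(Z'\cdot\theta')$, we have $Z\in M$.

**Step 4: its specialization.** The Abel map embeds $\mathcal C'$ as a closed subscheme of its compactified Jacobian [AK, Theorem 8.8]. The node corresponds to a non-invertible sheaf. Hence $j$ embeds the smooth locus of $\mathcal C'$ as a closed subscheme of $\operatorname{Pic}^0(\mathcal C')$. Thus $Z'$ specializes to the curve $X\setminus\{P',Q'\}\subset S'$.

A point of $S'$ is a line bundle on $X$ together with an isomorphism between its fibres at $P'$ and $Q'$. For $\mathcal O(x)$, this isomorphism matches the two values of the section $1$. As $x$ varies, it has a simple zero at one of the two points and a simple pole at the other.

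So, after labelling the points suitably, the closure of our curve in the line bundle attached to $S'$ meets the zero section once, transversally, at $P'-\bar\xi$. Here $\bar\xi$ is the pullback of $\xi$ to $X$. The class of the curve in $CH^2(S'_{\bar k})$ is therefore $\pi'^*[P'-\bar\xi]$.

The isogeny $\psi$ extends to an étale map of semiabelian models, and specialization commutes with flat pullback. Also $\Sigma([N^2]^*[y])=N^6y$ for $y\in B(\bar k)$. Hence
$$s(Z)=eN^{10}(P'-\bar\xi).$$
Since $4\bar\xi=K_X+P'+Q'$, we have
$$4(P'-\bar\xi)=(P'+Q'-K_X)+2(P'-Q').$$
The last term is killed by $eN$. The lemma now follows from (6). ∎

### 5.4. Conclusion

Suppose that $M/\ell$ is finite. By Lemma 5.1, some power $\ell^a$ kills $M\{\ell\}$. Fix $m$ with
$$\ell^m>2^{14}e\ell^a.$$
The group $M/\ell^m$ is finite. Let $Z_1,\dots,Z_r\in M$ represent its elements. Choose a finite extension $F_1/F$, with residue field $k_1$, such that:

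- $\operatorname{Gal}(\overline F/F_1)$ fixes every $Z_i$;
- every $s(Z_i)$ lies in $\ell^mB(k_1)$;
- $B[\ell^m]$ and a Weierstrass point $w$ of $X$ are rational over $k_1$.

Let $F''/F_1$ be any finite extension, with residue field $k''$, and let $Z\in M$ be fixed by $\operatorname{Gal}(\overline F/F'')$. Write $Z=Z_i+\ell^mY$ with $Y\in M$. For $\gamma\in\operatorname{Gal}(\overline F/F'')$, the element $\gamma Y-Y$ is $\ell^m$-torsion. So $\ell^aY$ is fixed, and $s(\ell^aY)\in B(k'')$. Therefore
$$\ell^as(Z)\in\ell^mB(k'').\tag{7}$$

We now construct a cycle that violates (7). Let $H$ be the product of the $\ell$-primary and $p$-primary parts of $B(k_1)$. Choose $h\in H$ whose image in $H/\ell^m$ has order $\ell^m$.

Let $F'/F_1$ be unramified of prime degree greater than $\max(\ell,p)^4$, with residue field $k'$. The corresponding part of $B(k')$ is still $H$. Otherwise some $y\in B(k')\setminus B(k_1)$ would have $\ell y$ or $py$ in $B(k_1)$. Its Galois orbit would then have at most $\max(\ell,p)^4$ elements, which is impossible.

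For every nontrivial character $\chi$ of $B(k')$, Weil's Riemann hypothesis for curves gives
$$\Big|\sum_{x\in X(k')}\chi(x-w)\Big|\le2\sqrt{|k'|}.$$
Consider the map $X(k')\to H$ sending $x$ to the $H$-component of $x-w$. Since $H$ is fixed, every fibre of this map has at least two points once $[k':k_1]$ is large.

Choose distinct points $P$ above $h$ and $Q$ above $h-b_H$, where $b_H$ is the $H$-component of $b$. Then $P-Q-b$ has order prime to $\ell p$. Since $K_X=2w$, the $H$-component of $e(P+Q-K_X)$ is $2eh$.

Apply (7) to the cycle of Lemma 5.2, and take the trace from $k''$ to $k'$. We obtain
$$2e\,\ell^aN^{10}\,[k'':k']\,h\in\ell^mH.$$
The integer $N$ is prime to $\ell$, and the $\ell$-part of $[k'':k']$ is at most $2^{13}$. Hence $\ell^m\le2^{14}e\ell^a$, contrary to the choice of $m$. So $CH^2(A_{\overline K})/\ell$ is infinite.

It remains to treat the Griffiths group. Algebraically trivial cycles form a divisible group, and cycles modulo homological equivalence form a finitely generated group. So $\operatorname{Griff}^2(A_{\overline K})/\ell$ is infinite. By the same divisibility, the $\ell$-torsion of the Griffiths group is a subquotient of $CH^2(A_{\overline K})[\ell]$, which is finite. An abelian group of finite rank with finite $\ell$-torsion is finite modulo $\ell$. Thus the Griffiths group has infinite rank. ∎

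## References

- [AK] A. Altman, S. Kleiman, *Compactifying the Picard scheme*, Adv. Math. 35 (1980).
- [BE] S. Bloch, H. Esnault, *The coniveau filtration and non-divisibility for algebraic cycles*, Math. Ann. 304 (1996).
- [BL] C. Birkenhake, H. Lange, *Complex Abelian Varieties*, 2nd ed., Springer, 2004.
- [Ce] G. Ceresa, *$C$ is not algebraically equivalent to $C^-$ in its Jacobian*, Ann. of Math. 117 (1983).
- [Cu] C. Curtis, *Modular representations of finite groups with split $(B,N)$-pairs*, Lecture Notes in Math. 131, 1970.
- [De1] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
- [De2] P. Deligne, *Hodge cycles on abelian varieties*, Lecture Notes in Math. 900, 1982.
- [DM] P. Deligne, D. Mumford, *The irreducibility of the space of curves of given genus*, Publ. Math. IHÉS 36 (1969).
- [ELS] J. Ellenberg, A. Logan, P. Srinivasan, *Certifying nontriviality of Ceresa classes of curves*, preprint.
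- [FC] G. Faltings, C.-L. Chai, *Degeneration of Abelian Varieties*, Springer, 1990.
- [FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton, 2012.
- [Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.
- [Ga] O. Gabber, appendix to J.-L. Colliot-Thélène, *Exposant et indice d'algèbres simples centrales non ramifiées*, Enseign. Math. 48 (2002).
- [GZ] Z. Gao, S.-W. Zhang, *Heights of Ceresa and Gross–Schoen cycles*, preprint.
- [Ha] R. Hain, *Torelli groups and geometry of moduli spaces of curves*, MSRI Publ. 28, 1995.
- [HM] R. Hain, M. Matsumoto, *Galois actions on fundamental groups of curves and the cycle $C-C^-$*, J. Inst. Math. Jussieu 4 (2005).
- [Ho] Y. Hoshi, *Galois-theoretic characterization of isomorphism classes of monodromically full hyperbolic curves of genus zero*, Nagoya Math. J. 203 (2011).
- [Hu] S. Humphries, *Normal closures of powers of Dehn twists in mapping class groups*, Glasgow Math. J. 34 (1992).
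- [Jo] D. Johnson, *An abelian quotient of the mapping class group $\mathcal I_g$*, Math. Ann. 249 (1980).
- [LSTX] A. Landesman, A. Swaminathan, J. Tao, Y. Xu, *Lifting subgroups of symplectic groups over $\mathbf Z/\ell\mathbf Z$*, Res. Number Theory 3 (2017).
- [MS] A. Merkurjev, A. Suslin, *$K$-cohomology of Severi–Brauer varieties and the norm residue homomorphism*, Izv. Akad. Nauk SSSR 46 (1982).
- [MT] M. Matsumoto, A. Tamagawa, *Mapping-class-group action versus Galois action on profinite fundamental groups*, Amer. J. Math. 122 (2000).
- [MW] *A trick to ensure positive Mordell–Weil rank*, arXiv:2603.04100.
- [No] M. Nori, *Cycles on the generic abelian threefold*, Proc. Indian Acad. Sci. 99 (1989).
- [OU] F. Oort, K. Ueno, *Principally polarized abelian varieties of dimension two or three are Jacobian varieties*, J. Fac. Sci. Univ. Tokyo 20 (1973).
- [Sca] F. Scavia, *Varieties over $\overline{\mathbf Q}$ with infinite Chow groups modulo almost all primes*, arXiv:2307.05729.
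- [Sch] C. Schoen, *Complex varieties for which the Chow group mod $n$ is not finite*, J. Algebraic Geom. 11 (2002).
- [Se1] J.-P. Serre, *Lettre à Marie-France Vignéras*, Œuvres IV, no. 137.
- [Se2] J.-P. Serre, appendix to K. Lauter, *Geometric methods for improving the upper bounds on the number of rational points on algebraic curves over finite fields*, J. Algebraic Geom. 10 (2001).
- [SR] *Nonvanishing of modified diagonal classes via semistable reduction*, arXiv:2612.00336.
- [To] B. Totaro, *Complex varieties with infinite Chow groups modulo 2*, Ann. of Math. 183 (2016).
- [Ye] J. Yelton, *Lifting images of standard representations of symmetric groups*, arXiv:1903.06148.
- [Z1] Yu. Zarhin, *Hyperelliptic jacobians without complex multiplication*, Math. Res. Lett. 7 (2000).
- [Z2] Yu. Zarhin, *Hyperelliptic jacobians without complex multiplication, doubly transitive permutation groups and projective representations*, arXiv:math/0201185.
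- [Z3] Yu. Zarhin, *Very simple 2-adic representations and hyperelliptic jacobians*, Moscow Math. J. 2 (2002).
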